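\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bB}{\mathbf{B}}
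\newcommand{\be}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\title[Bhargava's conjecture over small finite fields]{Hurwitz spaces, braided Hopf algebras, and Bhargava's conjecture over small finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Bhargava's conjecture on the number of degree $d$ extensions of $\F_q(t)$ with Galois group $\bS_d$ for every $q>(d-1)^2$ coprime to $d!$. In particular, the conjecture holds over every non-prime finite field of characteristic greater than $d$. For $d\ge 6$, it had been proved by Landesman--Levy for $q$ sufficiently large in terms of $d$.

The main new ingredient is a growth theorem in quantum algebra. If a connected graded braided Hopf algebra over a finite group has growth rate $\lambda$, then its group $\Ext^{n-j,n}$ has dimension at most $\lambda^je^{o(n)}$. We apply this to an enlargement of the Nichols algebra $\mathfrak{B}_d$ which has growth rate $d-1$ and computes the cohomology of the space of all smooth degree $d$ covers of the line.
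\end{abstract}

\maketitle

\section{Introduction}

Bhargava \cite{Bh} conjectured that the number of degree $d$ fields with Galois group $\bS_d$ grows linearly in the discriminant, with leading constant an explicit product of local masses. For $d\le 5$, this is a theorem over every global field of characteristic not $2$ \cite{BSW}. The proofs use parametrizations by prehomogeneous vector spaces, which are not available in higher degree.

Over $\F_q(t)$, one can instead count points on Hurwitz spaces using their cohomology, following Ellenberg--Venkatesh--Westerland \cite{EVW}. Landesman--Levy \cite{LL1,LL2} computed the stable cohomology and deduced Bhargava's conjecture for $q$ sufficiently large in terms of $d$. The restriction on $q$ comes from the unstable cohomology, which is exponentially large and has to be outweighed by the saving $q^{-j/2}$ in cohomological degree $j$.

In this paper we bound the unstable cohomology well enough to prove the conjecture over all non-prime finite fields of characteristic greater than $d$. Our starting point is the proposal of Chang \cite[\S1.2]{Ch} that the difficulty of such a counting problem should be measured by the size of a braided Hopf algebra.

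\subsection{Main results}

\subsubsection{Algebraic geometry}
For a union of conjugacy classes $c$ in a finite group $G$, let $\Hur^c_{G,n}$ be the Hurwitz space of marked $G$-covers of the plane with $n$ branch points of type $c$. Let $\cH^d_{n,\kappa}$ be the stack of smooth connected degree $d$ covers of $\PP^1$ with ramification profile $\kappa$ over $\infty$ and branch divisor of degree $n$ on $\A^1$. These covers need not be simply branched.

\begin{theorem}[Corollary \ref{cor:hur}, Theorem \ref{thm:towers}]\label{thm:intro-betti}
Uniformly in $j$, as $n\to\infty$,
\begin{enumerate}[(a)]
\item $\dim H^j(\Hur^c_{G,n})\le |c|^je^{o(n)}$;
\item $\dim H_c^{2n-j}(\cH^d_{n,\kappa})\le (d-1)^je^{o(n)}$, in characteristic $0$ or greater than $d$.
\end{enumerate}
\end{theorem}

For simply branched covers, the base in (a) is $\binom d2$. Allowing all smooth covers lowers it to $d-1$.

\subsubsection{Arithmetic statistics}
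For $g\in\bS_d$, let $|g|$ be $d$ minus the number of cycles of $g$. Bhargava's local mass is $m(z)=\sum_\kappa z^{|\kappa|}$, where $\kappa$ runs over the conjugacy classes of $\bS_d$. Set
\[
C_{d,q}=\frac1{1-q^{-1}}\prod_v\left(1-q^{-\deg v}\right)m\!\left(q^{-\deg v}\right),
\]
where $v$ runs over all places of $\F_q(t)$. An extension is \emph{primitive} if it has no proper intermediate field.

\begin{theorem}[proved in \S\ref{sec:proof}]\label{thm:main}
Let $d\ge3$, and let $q>(d-1)^2$ be a prime power coprime to $d!$. Let $b\to\infty$ through even integers.
\begin{enumerate}[(a)]
\item The number of degree $d$ extensions of $\F_q(t)$ with Galois group $\bS_d$ and discriminant $q^b$ is $(C_{d,q}+o(1))q^b$.
\item For some $\eta>0$, the number of primitive degree $d$ extensions of discriminant $q^b$, inversely weighted by automorphisms, is $C_{d,q}q^b+O(q^{(1-\eta)b})$.
\end{enumerate}
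In particular, both statements hold for $q=p^f$ whenever $p>d$ and $f\ge2$.
\end{theorem}

By the Riemann--Hurwitz formula, odd $b$ do not occur. For a generating conjugacy class $c$ in an arbitrary finite group, we obtain point counts for $q>|c|^2$ (Corollary \ref{cor:general}).

\subsubsection{Quantum algebra}
Both theorems rest on the following result, which applies in particular to every Nichols algebra over a finite group.

\begin{theorem}[Theorem \ref{thm:growth}]\label{thm:intro-hopf}
Let $H=\bigoplus_{n\ge0}H_n$ be a connected graded Hopf algebra in the category of complex Yetter--Drinfeld modules over a finite group. Suppose that $\dim H_n\le\lambda^ne^{o(n)}$ for some $\lambda\ge1$. Then, uniformly in $j$,
\[
\dim\Ext_H^{n-j,n}(\C,\C)\le\lambda^je^{o(n)}.
\]
\end{theorem}

\subsection{Motivation: The size of a Hopf algebra}
Let $\mathfrak B_d$ be the Nichols algebra of the transpositions in $\bS_d$. For $d\in\{3,4\}$, Chang \cite{Ch} identifies its cohomology with that of a space of possibly singular covers with resolvents. For general $d$, it computes intersection cohomology \cite{KS}, which has no direct interpretation as a count of fields.

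If we let branch points collide only when the cover stays smooth, then we count exactly fields, and there is still a Hopf algebra behind the count. Its dual has the three-term and commutation relations of $\mathfrak B_d$ but not the relations $(ij)^2=0$, and its Hilbert series is
\[
\frac1{(1-x)(1-2x)\cdots(1-(d-1)x)}.
\]
The hypothesis $q>(d-1)^2$ says precisely that this series converges at $x=q^{-1/2}$.

\subsection{Relation to previous work}
The closest earlier result is \cite[Theorem 1.2.4]{LL2}, which gives the count in Theorem \ref{thm:main}(a) for large $q$, with the constant expressed through configuration spaces. See \cite[\S7.5]{LS} for leading constants over function fields in general. We use the stable homology theorem of \cite{LL2} as an input; it is restated as Theorem \ref{thm:LL}.

The link between Hurwitz spaces and braided Hopf algebras is due to Ellenberg--Tran--Westerland \cite{ETW} and Kapranov--Schechtman \cite{KS}. Exponential Betti bounds appear in \cite{EVW,ETW}. Combining a stable range of slope $s$ with the cell count $(2|c|)^n$ leads to a threshold of about $(2|c|)^{2/s}$ for $q$. Ma \cite{Ma} has obtained much better slopes, but even slope $1/3$ would give about $d^{12}$ for simply branched covers by this route. Our threshold does not depend on the slope.

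Hurwitz spaces with collisions, their relation to a double bar construction, and the Koszul property in the case of $\bS_d$ are due to Bianchi \cite{Bi1,Bi2}. Lemma \ref{lem:tor} is a form of the usual argument for the commutativity of Hopf algebra cohomology (compare \cite{MPSW}). Lemma \ref{lem:orbit} is a variant of a theorem of Kulikov \cite{Ku}, proved with the braid moves of \cite{FV}.

\subsection{Further questions}
Among the $q$ coprime to $d!$, our argument misses exactly the primes $q$ with $d<q\le(d-1)^2$. It bounds Frobenius eigenvalues one at a time, and we expect that treating all these primes requires cancellation between eigenvalues. We also do not identify secondary terms.

\subsection{Outline of the paper}
Section \ref{sec:hopf} proves the growth theorem and is purely algebraic. Section \ref{sec:top} applies it to topological Hurwitz spaces. Section \ref{sec:stacks} treats stacks of towers of covers, which we need in order to remove imprimitive extensions. Section \ref{sec:count} proves Theorem \ref{thm:main}.

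\section{Notation and conventions}
\begin{enumerate}[(1)]
\item $\bS_d$ is the symmetric group, $\tau_d$ is its class of transpositions, and $\bB_a$ is the braid group on $a$ strands.
\item Algebra and topology are done with coefficients in $k=\C$. The cohomology of a stack over $\F_q$ is the $\mathbb Q_\ell$-cohomology of its base change to $\overline{\F}_q$.
\item Points of stacks are counted inversely weighted by automorphisms.
\item Extensions are taken up to isomorphism, and the Galois group of an extension is that of its Galois closure. Discriminants include the place $\infty$. An extension of $\F_q(t)$ is \emph{regular} if its constant field is $\F_q$.
\item A branch point or place is \emph{simple} if its inertia group is generated by a transposition.
\item A bound $e^{o(n)}$ means $O_\epsilon(e^{\epsilon n})$ for every $\epsilon>0$.
\end{enumerate}

\section{Braided Hopf algebras}\label{sec:hopf}

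We refer to \cite{HS} for background. Fix $0<x<1$, and for a graded vector space $M=\bigoplus_{D\ge0}M_D$ put
\[
\|M\|=\sum_D(\dim M_D)x^D.
\]
This is additive in exact sequences and multiplicative in tensor products.

\begin{theorem}\label{thm:growth}
Let $H$ be a connected graded Hopf algebra in the category of Yetter--Drinfeld modules over a finite group $\Gamma$. If $\|H\|<\infty$, then
\[
\|\Tor_a^H(k,k)\|\le x^ae^{o(a)}.
\]
\end{theorem}

Theorem \ref{thm:intro-hopf} follows by taking $a=n-j$ and $x$ close to $1/\lambda$.

\subsection{Yetter--Drinfeld modules over the bosonization}
Let $A=H\#k\Gamma$. It is an ordinary graded Hopf algebra with bijective antipode $S$, it is free over $H$, and $A_0=k\Gamma$. Let $\cO$ be the category of nonnegatively graded left Yetter--Drinfeld $A$-modules $M$ with $\|M\|<\infty$. Thus $M$ is a graded module and a graded comodule, with coaction $\delta(y)=y_{(-1)}\otimes y_{(0)}$ satisfying
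\begin{equation}\label{eq:yd}
\delta(hy)=h_{(1)}y_{(-1)}S(h_{(3)})\otimes h_{(2)}y_{(0)}.
\end{equation}
This is an abelian braided monoidal category. For $M\in\cO$, the group $\bB_a$ acts on $M^{\otimes a}$ by degree-preserving $A$-linear maps.

\begin{lemma}\label{lem:filtration}
If $Y\in\cO$ is concentrated in degrees at least $b$, then $Y$ has a finite filtration in $\cO$ whose quotients $Y_i$ satisfy $\|Y_i\|\le\|A\|x^b$.
\end{lemma}

\begin{proof}
The lowest nonzero graded piece $Y_D$ is a comodule over $A_0=k\Gamma$. It therefore contains some $y\ne0$ with $\delta(y)=g\otimes y$ and $g\in\Gamma$. By \eqref{eq:yd}, $Ay$ is a subobject of $Y$, and $\|Ay\|\le\|A\|x^D\le\|A\|x^b$.

Repeat this with $Y/Ay$. For any $N$, after finitely many steps the remaining quotient is concentrated in degrees above $N$. Its norm is then at most $\sum_{D>N}(\dim Y_D)x^D$, which is less than $\|A\|x^b$ for large $N$.
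\end{proof}

The important point is that the constant $\|A\|$ does not depend on $Y$ or $b$.

\subsection{Characters of braid groups in tensor powers}
For $Y\in\cO$ and a one-dimensional character $\chi$ of $\bB_s$, put
\[
\mu_s(Y,\chi)=\sum_D\left[(Y^{\otimes s})_D:\chi\right]x^D,
\]
where the bracket denotes multiplicity as a composition factor.

\begin{lemma}\label{lem:induced}
If $Y$ has a filtration in $\cO$ with $r$ quotients, each of norm at most $\rho$, then $\mu_s(Y,\chi)\le(s+1)^r\rho^s$.
\end{lemma}

\begin{proof}
By naturality of the braiding, $\bB_s$ preserves the tensor product filtration on $Y^{\otimes s}$, and the associated graded representation is $(Y_1\oplus\cdots\oplus Y_r)^{\otimes s}$. The group $\bB_s$ permutes the summands $Y_{i_1}\otimes\cdots\otimes Y_{i_s}$ through $\bS_s$, with at most $(s+1)^r$ orbits. The sum over an orbit is induced from one summand, which has norm at most $\rho^s$.

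It remains to show that $[\Ind_{B'}^{\bB_s}U:\chi]\le\dim U$ for a finite-dimensional representation $U$ of a finite index subgroup $B'$. Since induction is exact, we may assume that $U$ is simple. By Clifford's theorem, $\Ind U$ is semisimple over the normal core of $B'$. This core has finite index and $k$ has characteristic $0$, so $\Ind U$ is semisimple. Frobenius reciprocity gives the inequality.
\end{proof}

\begin{proposition}\label{prop:sign}
If $I\in\cO$ is concentrated in positive degrees, then $\mu_a(I,\sgn)\le x^ae^{o(a)}$.
\end{proposition}

\begin{proof}
Fix $b\ge1$ and put $Y=I^{\otimes b}$. Write $a=bs+u$ with $0\le u<b$. Replacing each strand by $b$ parallel strands gives a homomorphism $\bB_s\to\bB_a$. Through it, $\bB_s$ acts on $I^{\otimes a}=Y^{\otimes s}\otimes I^{\otimes u}$ by its usual action on the first factor. Let $\chi$ be the pullback of $\sgn$. Lemmas \ref{lem:filtration} and \ref{lem:induced} give an $r$, depending on $b$ but not on $s$, such that
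\[
\mu_a(I,\sgn)\le\mu_s(Y,\chi)\,\|I\|^u\le(s+1)^r\left(\|A\|x^b\right)^s\|I\|^u.
\]
Hence $\limsup_a\mu_a(I,\sgn)^{1/a}\le\|A\|^{1/b}x$. Now let $b\to\infty$.
\end{proof}

\subsection{Homology}
Make $A$ an object of $\cO$ using left multiplication and the coaction $h\mapsto h_{(1)}S(h_{(3)})\otimes h_{(2)}$. The idempotent $e=|\Gamma|^{-1}\sum_{g\in\Gamma}g$ satisfies $\delta(e)=1\otimes e$, so $Ae$ is a subobject. The counit gives an exact sequence
\[
0\to I\to Ae\to k\to0
\]
in $\cO$, with $I$ concentrated in positive degrees. The next lemma, together with Proposition \ref{prop:sign}, proves Theorem \ref{thm:growth}.

\begin{lemma}\label{lem:tor}
We have $\|\Tor_a^H(k,k)\|\le\mu_a(I,\sgn)$.
\end{lemma}

\begin{proof}
Let $K$ be the complex $I\to Ae$ in homological degrees $1$ and $0$. There are maps of complexes in $\cO$
\[
k\longleftarrow K^{\otimes a}\longrightarrow I^{\otimes a}[a].
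\]
The left one is a quasi-isomorphism. The right one is surjective, and its kernel lies in homological degrees less than $a$. Each term of this kernel is a sum of tensor products with at least one factor $Ae$. The tensor product of a projective $A$-module with any $A$-module, on either side, is projective. So these terms are projective over $A$, and hence over $H$. Applying $k\otimes^L_H-$ and taking homology in degree $a$, we obtain a graded injection
\[
\Tor_a^H(k,k)\hookrightarrow k\otimes_HI^{\otimes a}.
\]

Complexes in $\cO$ form a braided category with the Koszul sign rule. Thus $\bB_a$ acts compatibly on the three complexes by $A$-linear chain maps. It acts trivially on $k$. On $I^{\otimes a}[a]$, it acts by the usual action on $I^{\otimes a}$ twisted by $\sgn$. The image of our injection is therefore a subquotient of the $\bB_a$-representation $I^{\otimes a}$ on which $\bB_a$ acts by $\sgn$.
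\end{proof}

\section{Topology of Hurwitz spaces with collisions}\label{sec:top}

\subsection{Collision rules}
A \emph{collision rule} over a finite group $G$ consists of a finite $G$-set $Q$, a map $Q\to G$ that is equivariant for conjugation, an invariant weight $Q\to\mathbb Z_{>0}$, and a partially defined product on $Q$. We require that
\[
P(Q)=k\oplus kQ,
\]
with undefined products set to zero, is a graded associative and braided commutative algebra in Yetter--Drinfeld modules over $G$. We only use the following examples, all of which are partially multiplicative quandles in the sense of \cite{Bi1}.
\begin{enumerate}[(1)]
\item $Q=c$ is a union of conjugacy classes, all weights are $1$, and no products are defined.
\item $G\subset\bS_d$ and $Q=G-\{1\}$. The weight of $g$ is $|g|$, and the product $gh$ is defined when $|gh|=|g|+|h|$. We write $P(G)$ for the algebra. Associativity follows from $|gh|\le|g|+|h|$, and commutativity is the identity $gh=(ghg^{-1})g$.
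\item To a rule of type (2) we add finitely many copies of the set of transpositions in $G$, all of some weight $M$. No product involving these \emph{inert} elements is defined.
\end{enumerate}

The Hurwitz space $\Hur_n(Q)$ parametrizes $G$-covers of the complement of a finite set in $\C$, trivialized over a lower half-plane, whose local monodromies are lifted to labels in $Q$ of total weight $n$. Points may collide exactly when the product of their labels is defined, and the product labels the new point. In example (1), this space is $\Hur^c_{G,n}$.

\subsection{The double bar complex}
For $P=P(Q)$, put
\[
T_P(x)=\sum_{r,n}\dim\Tor^P_{r,n}(k,k)\,x^{2n-r},
\]
where $r$ is the homological degree and $n\ge r$ is the weight.

\begin{proposition}\label{prop:cells}
If $0<x<1$ and $T_P(x)<\infty$, then
\[
\sum_j\dim H_c^{2n-j}(\Hur_n(Q))\,x^j\le e^{o(n)}.
\]
\end{proposition}

\begin{proof}
We use Fox--Neuwirth cells, as in \cite{ETW}; compare \cite{Bi1}. Sort the points of a configuration into columns by real part, and order each column by imaginary part. Fixing this pattern and the labels, measured along a standard system of paths, gives an open cell of dimension $a+r$, where $a$ is the number of columns and $r$ the number of points. The codimension one faces are of two kinds. Two adjacent points of a column can collide if the product of their labels is defined. Two adjacent columns can merge by a shuffle, which changes the labels by the corresponding braid.

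Let $BP$ be the reduced bar complex of $P$. Since $P$ is braided commutative, the braided shuffle product and deconcatenation make $BP$ a differential graded Hopf algebra in Yetter--Drinfeld modules, with the Koszul sign rule. The first kind of face gives the differential of $BP$, and the second gives its product. Thus the cellular Borel--Moore complex of $\Hur_n(Q)$ is the weight $n$ part of $B(BP)$.

Let $H=H_*(BP)=\Tor^P(k,k)$. Filtering by the number of columns gives a spectral sequence
\[
\Tor^H_a(k,k)_{r,n}\Longrightarrow H^{\mathrm{BM}}_{a+r}(\Hur_n(Q)).
\]
We absorb the Koszul signs by regarding $H$ as a Hopf algebra in Yetter--Drinfeld modules over $G\times\mathbb Z/2$. Here $H_{r,n}$ has $\mathbb Z/2$-degree $r$, and the generator of $\mathbb Z/2$ acts on it by $(-1)^r$. Grade $H$ by $D=2n-r$. Then $H$ is connected and $\|H\|=T_P(x)$.

A class in $\Tor_a^H(k,k)$ of degree $D$ contributes to $j=2n-a-r=D-a$, and $a\le n$. Since $H_c^*$ is dual to Borel--Moore homology, the sum in question is at most $\sum_{a\le n}x^{-a}\|\Tor_a^H(k,k)\|$. We conclude by Theorem \ref{thm:growth}.
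\end{proof}

\begin{corollary}\label{cor:hur}
We have $\dim H^j(\Hur^c_{G,n})\le|c|^je^{o(n)}$, uniformly in $j$.
\end{corollary}

\begin{proof}
In example (1), the differential of $BP$ vanishes, so $T_P(x)=(1-|c|x)^{-1}$. Apply Proposition \ref{prop:cells} and Poincar\'e duality.
\end{proof}

\begin{remark}
The base $|c|$ cannot be lowered in general. If $G$ is abelian and $|c|\ge2$, then $H_{n-1}(\Hur^c_{G,n})$ is the degree $n$ part of a free Lie superalgebra on $|c|$ generators, whose dimension is asymptotic to $|c|^n/n$.
\end{remark}

\subsection{Symmetric groups and wreath products}
Let $\be=(e_1,\ldots,e_s)$ be a sequence of integers $e_i\ge2$ with product $d$. Let
\[
W_\be=\bS_{e_1}\wr\cdots\wr\bS_{e_s}\subset\bS_d
\]
be the stabilizer of a chain of partitions of $\{1,\ldots,d\}$ with blocks of sizes $1,e_1,e_1e_2,\ldots,d$. The case $s=1$ is $\bS_d$ itself.

\begin{proposition}\label{prop:wreath}
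Let $0<x<1/(d-1)$.
\begin{enumerate}[(a)]
\item $T_{P(W_\be)}(x)\le\prod_{j=0}^{d-1}(1-jx)^{-1}$.
\item If we add a given number of inert elements of weight $M$, then $T_P(x)$ remains finite for all large $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{swap} is an involution in $W=W_\be$ that exchanges two blocks lying in a common block of the next partition and fixes all other points. The set of swaps is closed under conjugation. By induction on $s$, we will order the swaps and declare certain pairs of swaps \emph{normal}, so that:
\begin{enumerate}[(i)]
\item multiplication in $P(W)$ maps the words all of whose adjacent pairs are normal bijectively onto the basis $W$;
\item the product of a non-normal pair is zero or equals the product of a lexicographically smaller pair.
\end{enumerate}
The induction starts with the trivial group on one point.

Write $W=W'\wr\bS_e$, where $e=e_s$, acting on blocks $\Omega_1,\ldots,\Omega_e$ of size $l=d/e$. The \emph{level} of a swap is the largest $i$ such that it moves a point of $\Omega_i$. A swap of level $i$ is either \emph{inner}, meaning a swap of the copy of $W'$ on $\Omega_i$, or \emph{outer}, meaning that it exchanges $\Omega_i$ with some $\Omega_h$ for $h<i$. There are $(i-1)|W'|$ outer swaps of level $i$, each of weight $l$. Order the swaps by level, extending within each level the given order on inner swaps. Call $(u,v)$ normal if $u$ has smaller level than $v$, or if both are inner of the same level and form a normal pair for $W'$.

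To prove (i), let $g\in W'\wr\bS_i$. Then $g=g'u$ uniquely, with $g'\in W'\wr\bS_{i-1}$ and with $u$ either an element of $W'$ acting on $\Omega_i$ or an outer swap of level $i$. Indeed, if $g\Omega_h=\Omega_i$ with $h<i$, then $u$ is the swap agreeing with $g$ on $\Omega_h$. We have $|g|=|g'|+|u|$ because $g'$ fixes $\Omega_i$ pointwise. Iterating gives (i).

To prove (ii), let $(u,v)$ be non-normal. If $u$ has larger level than $v$, use $uv=v(vuv)$. Otherwise the levels agree, and there are four cases.
\begin{itemize}
\item If both swaps are inner, use the induction hypothesis.
\item If both are outer and exchange the same two blocks, then $|uv|\le2l-2$, so the product is zero.
\item If $u$ is outer and we are not in the previous case, then $uv=(uvu)u$, and $uvu$ has smaller level.
\item If $u$ is inner and $v$ is outer, then $w=vuv$ has smaller level, and $uv=vw=w(wvw)$.
\end{itemize}

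Properties (i) and (ii) say that $P(W)$ has a quadratic Gr\"obner basis whose leading words are the non-normal pairs. By \cite{Pr,An}, $\dim\Tor^{P(W)}_{r,n}(k,k)$ is then at most the number of words of length $r$ and weight $n$ with no normal adjacent pair. Let $U_W$ be the generating series of such words, in which a letter of weight $w$ contributes $x^{2w-1}$. In such a word, the levels weakly decrease. The part of any one level consists of words of the same kind for $W'$, separated by arbitrary outer swaps. Therefore
\[
U_W=\prod_{i=0}^{e-1}\left(U_{W'}^{-1}-i|W'|x^{2l-1}\right)^{-1},
\]
provided that each factor is positive.

Put $\Pi=\prod_{j=1}^{l-1}(1-jx)$, so that $U_{W'}^{-1}\ge\Pi$ by induction. Since $d\ge2l$, we have $1-jx\ge(d-1-j)x\ge lx$ for $j<l$. Thus $lx\Pi\ge(lx)^l\ge|W'|x^{2l-1}$, and
\[
U_{W'}^{-1}-i|W'|x^{2l-1}\ge(1-ilx)\Pi\ge\prod_{j=0}^{l-1}\bigl(1-(il+j)x\bigr)>0.
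\]
Multiplying over $i$ proves (a).

For (b), add the $N$ inert elements as letters, and declare every pair containing one of them non-normal. Properties (i) and (ii) persist, and the generating series becomes $(U_W^{-1}-Nx^{2M-1})^{-1}$. This converges for large $M$.
\end{proof}

\begin{corollary}
For every $d\ge2$, we have $\dim\Ext_{\mathfrak B_d}^{n-j,n}(k,k)\le(d-1)^je^{o(n)}$.
\end{corollary}

\begin{proof}
The Hopf subalgebra of $\Tor^{P(\bS_d)}(k,k)$ generated by $\Tor_{1,1}=k\tau_d$ surjects onto $\mathfrak B_d$. Hence $\mathfrak B_d$ has growth rate at most $d-1$, and Theorem \ref{thm:intro-hopf} applies.
\end{proof}

\section{The stacks of towers $\cH^\be$}\label{sec:stacks}

From now on, $q$ is a power of a prime $p>d$. Fix a conjugacy class $\kappa$ of $\bS_d$ and an integer $h\ge0$. We always assume that $n\equiv|\kappa|\pmod2$.

\begin{definition}
Let $\cH^\be_{n,\kappa,h}$ be the reduced stack over $\mathbb Z[1/d!]$ parametrizing:
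\begin{enumerate}[(1)]
\item a tower $Y_0\to Y_1\to\cdots\to Y_s=\PP^1$ of smooth proper geometrically connected curves, with maps of degrees $e_1,\ldots,e_s$, such that $Y_0\to\PP^1$ has profile $\kappa$ over $\infty$ and branch divisor of degree $n$ on $\A^1$;
\item an ordered choice of $h$ distinct simple branch points of $Y_0\to\PP^1$ in $\A^1$.
\end{enumerate}
\end{definition}

This is a separated Deligne--Mumford stack of finite type, quasi-finite over $\Sym^n(\A^1)$. For $\be=(d)$ and $h=0$, it is the stack $\cH^d_{n,\kappa}$ of the introduction.

\subsection{Betti numbers}
We use two standard facts over a strictly Henselian trait of mixed characteristic $(0,p)$. First, Hurwitz stacks for a group of order prime to $p$ are proper and \'etale over the corresponding colored configuration spaces \cite{RW}. Second, the compactly supported cohomology of a local system with finite monodromy on such a configuration space is preserved by specialization \cite[Proposition 7.7 and its proof]{EVW}.

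\begin{theorem}\label{thm:towers}
Let $d\ge2$ and $0<x<1/(d-1)$. Over $\C$ and over $\F_q$,
\[
\sum_j\dim H_c^{2n-j}(\cH^\be_{n,\kappa,h})\,x^j\le e^{o(n)}.
\]
\end{theorem}

\begin{proof}
Write $\cH=\cH^\be_{n,\kappa,h}$ and $W=W_\be$. Stratify $\cH$ by the multiplicities in the branch divisor. Up to universal homeomorphism, each stratum is an open and closed substack of a Hurwitz stack of $W$-covers. So specialization is an isomorphism on $H_c^*$ of each stratum, and by excision on $H_c^*(\cH)$. We may therefore work over $\C$.

Let $X\to\cH(\C)$ be the $W$-torsor of trivializations of the tower over a lower half-plane. By Riemann's existence theorem, its points are configurations labeled by local monodromies in $W$, with $h$ simple points marked. Suppose that branch points with monodromies $g_1,\ldots,g_r$ collide inside a small disc. The preimage of the disc in $Y_0$ has Euler characteristic $d-\sum|g_i|$ and has $d-|g_1\cdots g_r|$ boundary circles. It is thus a union of discs exactly when $|g_1\cdots g_r|=\sum|g_i|$.

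If equality holds, the map on each disc is isomorphic to a polynomial tending to a power map, and the tower converges to the tower with local monodromy $g_1\cdots g_r$. If not, the smooth cover with that local monodromy has a branch divisor of smaller degree, and there is no limit in $\cH$. Marked points must remain simple, so they never collide with other points.

Let $Q$ be the collision rule for $W$ with $h$ inert copies of its transpositions, of weight $M$. We have identified $X$ with an open and closed subspace of $\Hur_{n+h(M-1)}(Q)$. It is cut out by the conditions that the cover is connected, has class $\kappa$ at $\infty$, and has one label from each inert copy. Since $H_c^*(\cH)=H_c^*(X)^W$, the theorem follows from Propositions \ref{prop:cells} and \ref{prop:wreath} with $M$ large and fixed.
\end{proof}

\subsection{The stable range}
We quote the following special case of the theorem of Landesman--Levy.

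\begin{theorem}[{\cite[Theorem 1.4.6]{LL2}}]\label{thm:LL}
Let $c_1$ be a conjugacy class generating a finite group $G$. There are constants $I,J$, depending only on $(G,c_1)$, with the following property. Let $c_2,\ldots,c_u$ be conjugacy classes, not necessarily distinct from $c_1$ or from each other. Let $S$ be the space of configurations in $\C$ with $n_\nu$ points of color $\nu$. Let $Z$ be a component of the space of marked connected $G$-covers with monodromy $c_\nu$ at the points of color $\nu$. Then $H_i(Z,\mathbb Q)\to H_i(S,\mathbb Q)$ is an isomorphism whenever $n_1>Ii+J$.
\end{theorem}

In the notation of \cite{LL2}, the rack $c$ is the disjoint union of those $c_\nu$ with $n_\nu>0$. The quotient $c/c_1$ is a trivial rack because $c_1$ generates $G$, so its Hurwitz space is $S$.

\begin{lemma}\label{lem:orbit}
Let $N$ be large in terms of $d$. Let $C_1,\ldots,C_r$ be conjugacy classes of $\bS_d$, and let $g\in\bS_d$ satisfy $|g|\equiv N+\sum|C_i|\pmod 2$. Consider the tuples $(g_1,\ldots,g_r,t_1,\ldots,t_N)$ with $g_i\in C_i$ and $t_j\in\tau_d$ that generate $\bS_d$ and have product $g$. They form a single nonempty orbit under the braids whose permutation fixes $1,\ldots,r$.
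\end{lemma}

\begin{proof}
An entry can be moved past its neighbors while keeping either it or them unchanged. An adjacent pair $(t,t)$ can be moved anywhere without changing any entry. Carrying such a pair around another entry conjugates the pair by that entry and changes nothing else.

Since $N$ is large, some transposition occurs $2d-1$ times among the $t_j$. Without changing the $g_i$, we can therefore form $d-1$ pairs such that the remaining entries generate $\bS_d$, and then give these pairs arbitrary values.

Place a pair $(t,t)$ after $g_i$, and move one $t$ to the left of $g_i$, so that $g_i$ becomes $tg_it$. Then return both transpositions to the right while keeping the other entries unchanged. Repeating this, we can give each $g_i$ a chosen value in $C_i$. Finally, use the pairs to make the $t_j$ generate $\bS_d$. Their product is now determined, and generating tuples of $N$ transpositions with a given product form one braid orbit \cite{Kl}. Such tuples exist because $N$ is large and has the right parity.
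\end{proof}

Let $\cC_{n,h}$ parametrize configurations in $\A^1$ colored by nontrivial conjugacy classes of $\bS_d$ of total weight $n$, with an ordered choice of $h$ distinct points of color $\tau_d$. It is a disjoint union of colored configuration spaces. For each component $S$, let $Z_S\to S$ be the finite \'etale cover parametrizing degree $d$ covers with these branch data, profile $\kappa$ at $\infty$, and geometric monodromy group $\bS_d$.

\begin{proposition}\label{prop:stable}
There is a $\delta\in(0,\frac12)$ such that the following holds over $\F_q$ for all large $n$. If $\dim S>(1-\delta)n$, then the color $\tau_d$ occurs in $S$, and $H^i(S)\to H^i(Z_S)$ is an isomorphism for $i\le2\delta n$.
\end{proposition}

\begin{proof}
Every color other than $\tau_d$ has weight at least $2$. So more than $(1-2\delta)n-h$ points are unmarked and of color $\tau_d$. Pullback along a finite \'etale surjection is injective on cohomology, so by specialization we may work over $\C$. By Lemma \ref{lem:orbit}, $Z_S$ is nonempty and connected. It is finitely covered by a space $Z$ as in Theorem \ref{thm:LL}. For small $\delta$ and $i\le2\delta n$, the composite of the injections $H^i(S)\to H^i(Z_S)\to H^i(Z)$ is an isomorphism.
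\end{proof}

\section{Counting extensions of $\F_q(t)$}\label{sec:count}

\subsection{Small Frobenius eigenvalues}
We use the Grothendieck--Lefschetz trace formula and Deligne's bounds for stacks \cite[Theorems 1.1 and 1.4]{Su}.

\begin{lemma}\label{lem:small}
Let $\lambda\ge1$ and $q>\lambda^2$. Let $\mathcal X_n$ be separated Deligne--Mumford stacks of finite type over $\F_q$, of dimension at most $n$, such that $\sum_j\dim H_c^{2n-j}(\mathcal X_n)x^j\le e^{o(n)}$ for all $0<x<1/\lambda$.
\begin{enumerate}[(a)]
\item $\#\mathcal X_n(\F_q)\le q^ne^{o(n)}$.
\item For every $\delta>0$ there is an $\eta>0$ such that the Frobenius eigenvalues $\alpha$ on $H_c^*(\mathcal X_n)$ with $|\alpha|\le q^{(1-\delta)n}$ satisfy $\sum|\alpha|=O(q^{(1-\eta)n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
An eigenvalue on $H_c^{2n-j}$ has $|\alpha|\le q^{n-j/2}$, which gives (a). Choose $0<\theta<1$ with $x=q^{-\theta/2}<1/\lambda$. If also $|\alpha|\le q^{(1-\delta)n}$, a weighted geometric mean of the two bounds gives $|\alpha|\le x^jq^{n-(1-\theta)\delta n}$. Summing gives (b).
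\end{proof}

\begin{corollary}\label{cor:general}
Let $c$ be a conjugacy class generating a finite group $G$. Let $q>|c|^2$ be any prime power coprime to $|G|$ such that $c$ is closed under $q$th powers. There is an $\eta>0$ such that every geometrically irreducible component $Z/\F_q$ of the stack of connected $G$-covers of $\A^1$ with $n$ branch points of type $c$ has
\[
\#Z(\F_q)=q^n-q^{n-1}+O(q^{(1-\eta)n}).
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:LL}, the only eigenvalues on $H_c^*(Z)$ of absolute value above $q^{(1-\delta)n}$ are those of the configuration space, for some $\delta>0$ and all large $n$. The others are handled by Corollary \ref{cor:hur} and Lemma \ref{lem:small}.
\end{proof}

For the rest of the paper, assume that $d\ge3$ and $q>(d-1)^2$. In particular, $q\ge5$.

\subsection{The local model}
Let $\sigma\in\bS_h$ have $h_e$ cycles of length $e$. A superscript $\sigma$ will denote the twisted form over $\F_q$ in which Frobenius permutes the $h$ marked points by $\sigma$. For an extension or a colored configuration, let $\nu_e$ be the number of finite simple places of degree $e$. The number of markings that make it a point of the twisted form is
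\[
\phi_\sigma=\prod_ee^{h_e}\,(\nu_e)_{h_e},
\]
where $(\nu)_i=\nu(\nu-1)\cdots(\nu-i+1)$. As $h$ and $\sigma$ vary, the $\phi_\sigma$ span all polynomials in the $\nu_e$.

Let $\mathbb E$ denote expectation in the model where each finite place $v$ is simple independently, with probability $\pi_v=q^{-\deg v}/m(q^{-\deg v})$. Put
\[
C_0=\prod_{v\ne\infty}(1-q^{-\deg v})\,m(q^{-\deg v}).
\]

\begin{lemma}\label{lem:model}
For every $\delta>0$ there is an $\eta>0$ such that:
\begin{enumerate}[(a)]
\item $\#\cC^\sigma_{n,h}(\F_q)=C_0\,\mathbb E[\phi_\sigma]\,q^n+O(q^{(1-\eta)n})$;
\item the eigenvalues with $|\alpha|\le q^{(1-\delta)n}$ contribute $O(q^{(1-\eta)n})$ in total to the trace formula for this count.
\end{enumerate}
\end{lemma}

\begin{proof}
Frobenius acts by the scalar $q^i$ on $H^i$ of an ordered configuration space of $\A^1$. Hence the count is the value at $q$ of a polynomial $R_n(y)=\sum_ia_{n,i}y^i$ that does not depend on $q$, and $a_{n,i}q^i$ is the contribution of the eigenvalues of absolute value $q^i$.

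Let $N_e(y)=\frac1e\sum_{f\mid e}\mu(e/f)y^f$ be the polynomial counting finite places of degree $e$. Assigning a conjugacy class to each place gives
\begin{equation}\label{eq:euler}
\sum_nR_n(y)z^n=\prod_{e\ge1}m(z^e)^{N_e(y)}\cdot\prod_{e\ge1}(N_e(y))_{h_e}\left(\frac{ez^e}{m(z^e)}\right)^{h_e},
\end{equation}
where on the left $n$ runs over all nonnegative integers. This holds for prime powers $y$, and therefore for all complex $y$.

The coefficient of $z^i$ in $m(z)$ is at most $2^{i-1}$ for $i\ge1$, so $|m(z)-1|<1$ for $|z|<1/3$. For $y=q$, the first product in \eqref{eq:euler} equals
\[
(1-qz)^{-1}\prod_{v\ne\infty}(1-z^{\deg v})\,m(z^{\deg v}).
\]
Since $m(z)=1+z+O(z^2)$, the only singularity of \eqref{eq:euler} in $|z|<\min(q^{-1/2},1/3)$ is at most a simple pole at $z=1/q$. Its residue gives (a).

If $|y|=4$, then $|N_e(y)|\le4^e$, so \eqref{eq:euler} converges for $|z|<1/4$, locally uniformly in $z$ and uniformly in $y$. Cauchy's estimates in $z$ and $y$ give $|a_{n,i}|\le4^{n-i}e^{o(n)}$. The contribution in (b) is thus at most $q^n(4/q)^{\delta n}e^{o(n)}$.
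\end{proof}

\subsection{Inclusion--exclusion over subfields}
Let $K/F$ be a regular degree $d$ extension of $F=\F_{q^r}(t)$. Put
\[
w(K)=\sum(-1)^{s-1},
\]
where the sum is over all chains of fields $K=K_0\supsetneq K_1\supsetneq\cdots\supsetneq K_s=F$. Then $w(K)$ is bounded in terms of $d$, and $w(K)=1$ if $K$ is primitive. Call $K$ \emph{exceptional} if it has two distinct maximal proper subextensions.

\begin{lemma}\label{lem:weights}
\begin{enumerate}[(a)]
\item If $K$ is neither primitive nor exceptional, then $w(K)=0$.
\item If $K$ has a simple place, then it is not exceptional. If it is also primitive, then its arithmetic and geometric monodromy groups are $\bS_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), inserting or deleting the unique maximal proper subextension is a sign-reversing involution on chains.

For (b), form the graph on $\{1,\ldots,d\}$ whose edges are the transpositions in the Galois group. A transposition preserves every block of any block system with blocks of size at least $2$. So the components of the graph form a block system refining all of these, and its blocks have size at least $2$. It corresponds to the unique maximal proper subextension. If $K$ is primitive, then the graph is connected and the group is $\bS_d$. The geometric monodromy group is a normal subgroup containing a transposition, so it is also $\bS_d$.
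\end{proof}

Let $\mathcal K_{n,\kappa}$ be the set of regular degree $d$ extensions of $\F_q(t)$ with profile $\kappa$ at $\infty$ and discriminant $q^{n+|\kappa|}$.

\begin{proposition}\label{prop:weighted}
For every polynomial $\phi$ in the $\nu_e$, there is an $\eta>0$ such that
\[
\sum_{K\in\mathcal K_{n,\kappa}}\frac{w(K)\phi(K)}{\#\Aut(K)}=C_0\,\mathbb E[\phi]\,q^n+O(q^{(1-\eta)n}).
\]
\end{proposition}

\begin{proof}
We may assume that $\phi=\phi_\sigma$. Put
\[
A_n(r)=\sum_\be(-1)^{s-1}\#\cH^{\be,\sigma}_{n,\kappa,h}(\F_{q^r}),\qquad M_n(r)=\#\cC^\sigma_{n,h}(\F_{q^r}),
\]
where $s$ is the length of $\be$. Towers correspond to chains of subfields, so the sum to be estimated is $A_n(1)$.

Take $\delta$ as in Proposition \ref{prop:stable}, and compare the contributions of each component $S$ of $\cC_{n,h}$. If $\dim S\le(1-\delta)n$, both contributions are $O_n(q^{r(1-\delta)n})$. Otherwise, every cover over $S$ has a simple place, so by Lemma \ref{lem:weights} the contribution to $A_n(r)$ is $\#Z_S^\sigma(\F_{q^r})$. By Proposition \ref{prop:stable} and Poincar\'e duality, this is $\#S^\sigma(\F_{q^r})+O_n(q^{r(1-\delta)n})$. Thus, for each large $n$,
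\[
A_n(r)-M_n(r)=O_n(q^{r(1-\delta)n})\qquad(r\ge1).
\]

Both $A_n(r)$ and $M_n(r)$ are finite sums $\sum_\alpha m_\alpha\alpha^r$. The estimate forces their terms with $|\alpha|>q^{(1-\delta)n}$ to agree exactly, so the dependence of its implied constant on $n$ does not matter. At $r=1$, the remaining terms are $O(q^{(1-\eta)n})$. For $A_n$ this follows from Theorem \ref{thm:towers} and Lemma \ref{lem:small}(b), and for $M_n$ it is Lemma \ref{lem:model}(b). We conclude by Lemma \ref{lem:model}(a).
\end{proof}

\begin{lemma}\label{lem:exceptional}
For some $\eta>0$, there are $O(q^{(1-\eta)b})$ exceptional regular degree $d$ extensions of $\F_q(t)$ of discriminant $q^b$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:towers} and Lemma \ref{lem:small}(a), there are at most $q^{b'}e^{o(b')}$ regular extensions of degree at most $d$ and discriminant at most $q^{b'}$.

An exceptional $K$ is a compositum $K_1K_2$ of proper subextensions, and $\Disc(K_i)^{[K:K_i]}\le q^b$. If both indices $[K:K_i]$ are at least $3$, there are at most $q^{2b/3}e^{o(b)}$ possibilities for $K$.

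Suppose instead that $[K:K_1]=2$, and let $\Disc(K_1)=q^{b_1}$, so that $b_1\le b/2$. The discriminant divisors satisfy $D_K=2D_{K_1}+E$, where $E$ is the norm of the relative discriminant and has degree $b-2b_1$. By Lemma \ref{lem:weights}(b), no place has multiplicity $1$ in $D_K$. So $E$ is the sum of a reduced divisor supported on $D_{K_1}$ and a divisor with all multiplicities at least $2$.

A divisor of degree at most $b$ involves $o(b)$ places. Given $K_1$, there are therefore at most $q^{b/2-b_1}e^{o(b)}$ choices for $E$, and then $e^{o(b)}$ choices for the relative discriminant. The curve of $K_1$ has genus at most $b_1/2$, so at most $2^{b_1+1}$ quadratic extensions share a relative discriminant. The total is at most
\[
\sum_{b_1\le b/2}q^{b_1}\,q^{b/2-b_1}\,2^{b_1}e^{o(b)}\le(2q)^{b/2}e^{o(b)},
\]
which suffices because $q>2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
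A ramified primitive extension is regular. Exceptional extensions have all $\nu_e=0$. So Proposition \ref{prop:weighted} and Lemmas \ref{lem:weights} and \ref{lem:exceptional} give
\begin{equation}\label{eq:primitive}
\sum_{\substack{K\in\mathcal K_{n,\kappa}\\ K\text{ primitive}}}\frac{\phi(K)}{\#\Aut(K)}=C_0\,\mathbb E[\phi]\,q^n+O(q^{(1-\eta)n})
\end{equation}
for every polynomial $\phi$ in the $\nu_e$.

For even $b$, the integer $n=b-|\kappa|$ has the required parity for every $\kappa$. Take $\phi=1$ and sum over $\kappa$. The main term is $C_0\,m(q^{-1})\,q^b=C_{d,q}q^b$, which proves (b).

For (a), fix $E\ge1$ and put
\[
L=\sum_{\substack{v\ne\infty\\ \deg v\le E}}\pi_v,\qquad\phi=\left(\frac{\nu_1+\cdots+\nu_E}{L}-1\right)^2.
\]
Then $\phi\ge0$, and $\mathbb E[\phi]\le1/L$ by independence. A primitive extension whose Galois group is not $\bS_d$ has no simple place by Lemma \ref{lem:weights}(b), so it has $\phi=1$. By \eqref{eq:primitive}, the weighted number of such extensions of discriminant $q^b$ is at most $(C_{d,q}/L+o(1))q^b$. Since $L\to\infty$ as $E\to\infty$, this number is $o(q^b)$. Extensions with Galois group $\bS_d$ are primitive and have no nontrivial automorphisms, so (a) follows from (b). \qed

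\end{document}
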